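\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,bbm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A gapped $SU(2)$-invariant spin liquid for spin $1/2$ on the square, triangular and kagome lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite-range spin-$1/2$ Hamiltonians on the square, triangular and kagome lattices which are invariant under spin rotations, time reversal and the whole space group, and whose ground state is a gapped $\bZ_2$ spin liquid. A representation by a dilute hard core gas yields local topological quantum order and stability of the gap. The construction works for every spin and every crystal of dimension at least two.
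\end{abstract}

\maketitle

\section{Introduction}

A gapped spin liquid is a phase of a quantum magnet which has a spectral gap, breaks no symmetry, and cannot be deformed into a product state. The notion goes back to the resonating valence bond (RVB) states that Anderson proposed for spin $1/2$ on the triangular and square lattices \cite{And}. It is of particular interest when the interaction is $SU(2)$-invariant and the spin per unit cell is a half-odd integer, as on these lattices and on the kagome lattice. The Lieb--Schultz--Mattis theorem and its extensions \cite{LSM,Has,NS} then forbid a unique gapped ground state on suitable tori. In one dimension a gap forces a symmetry to break \cite{AL,OTT}. In two dimensions one expects a further possibility: several ground states on the torus which no local observable distinguishes, and which have a common symmetric thermodynamic limit.

To our knowledge, this possibility has not been proved to occur for any $SU(2)$-invariant spin-$1/2$ Hamiltonian with the translation symmetry of one of these three lattices. The problem is discussed in \cite{Sei,CF,ZWS}, and the known results fall into three groups.

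The first group gives up spin rotations. It contains the toric code \cite{Kit} and the quantum dimer models \cite{RK,MS,MSP}; see \cite{Xu} for recent work on the gap of triangular lattice dimer models. The second group changes the lattice. Raman, Moessner and Sondhi \cite{RMS} obtain an $SU(2)$-invariant liquid from an expansion on heavily decorated lattices, and the solvable models of \cite{Wan,YL} put a cluster of spins at each vertex of a honeycomb. The third group keeps both the symmetry and the lattice, and studies RVB wave functions and their parent Hamiltonians \cite{CCK,Fuj,Sei,CF,SPCP,ZWS,CP}. This comes closest to a solution. On the kagome lattice there is a parent Hamiltonian with exactly the four expected ground states \cite{SPCP,ZWS}, but its gap has not been proved. The main obstacle is that different valence bond configurations are not orthogonal, and that no parameter makes their overlaps small.

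Much more is known about valence bond solids \cite{AKLT}. Building on \cite{KLT}, Lucia, Moon and Young \cite{LMY} proved local topological quantum order (LTQO) for the AKLT model on decorated hexagonal lattices, and deduced stability of the gap by the method of \cite{BHM,BH,MZ}. See \cite{JNY,Kas} for the undecorated lattice. The idea of \cite{LMY} is to express ground state expectations through a classical hard core gas which a large length, the decoration, makes dilute. Estimates on the gas that are uniform in the boundary condition are then turned into operator norm bounds by working in an enlarged Hilbert space.

In this work we construct gapped spin liquids which also involve a large length. Since the lattice may not be decorated, we put the large length into the wave function. The particles of a dilute hard core gas cut the lattice into large tiles. Each tile carries a singlet from which its particle can be read off exactly, and neighboring tiles are joined by valence bonds which resonate as in an odd $\bZ_2$ gauge theory \cite{MSF}. Superposing all configurations of the gas restores every lattice symmetry. In an enlarged Hilbert space, a circuit of bounded depth separates the gas from a toric code. The gap, LTQO and stability of the spin model then follow from estimates on the gas.

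Our gas must also leave no large holes, so that the tiles are bounded. For this reason we do not sum a cluster expansion as in \cite{LMY}, but use a birth and death process \cite{FFG}. We analyze it by path coupling with a burn-in period \cite{BD,DF}. Several other ingredients are borrowed. These are the passage from a Markov generator to a Hamiltonian \cite{RK,Hen}, the detection of valence bonds by projections onto maximal spin \cite{Kle}, and the coarse graining of the toric code by local unitaries \cite{AV}. Topological phases on fluctuating graphs were explored in \cite{Fre}. Writing a low entropy configuration into tiles with recognizable markers is the idea behind Krieger's embedding theorem \cite{Kri}.

Our result is an existence theorem. The range of the interaction is finite but very large, and we make no claim about nearest-neighbor Heisenberg models or nearest-neighbor RVB states.

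Section~\ref{sec:results} states the results. Section~\ref{sec:stability} derives the gap, LTQO and stability from one proposition about the enlarged system. The ground states are constructed in Section~\ref{sec:gs}, and the proposition is proved in Section~\ref{sec:ind}. Some lemmas on counting and on the toric code are collected in Section~\ref{sec:app}.

\section{Setup and main results}\label{sec:results}

Fix $d\ge2$ and a locally finite, face-to-face decomposition of $\bR^d$ into compact convex polytopes which is invariant under a crystallographic group $G$. The lattice $\Gamma$ is the graph formed by its vertices and edges. The square, triangular and kagome lattices with their full space groups are examples. So is any crystal, with its Delaunay decomposition.

We normalize so that $0\in\Gamma$ and all polytopes have diameter at most one. Then every point of $\bR^d$ is within distance one of a site, and the graph distance satisfies
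\[
|x-y|\le\dist(x,y)\le\kappa|x-y|
\]
for some $\kappa\ge1$. Distances are Euclidean unless we write $\dist$, and $B_x(n)$ is the set of sites $y$ with $|x-y|\le n$. If $\mathbb L\subset G$ is the group of translations, we set $\Gamma_L=\Gamma/L\mathbb L$ and $G_L=G/L\mathbb L$. The integer $L$ is always even, so $|\Gamma_L|$ is even. Let $L^*$ be one tenth of the length of a shortest nonzero vector of $L\mathbb L$. Balls of radius at most $2L^*$ in $\Gamma_L$ are identified with balls in $\Gamma$.

Each site carries a spin $S\in\{\frac12,1,\frac32,\dots\}$, and $\cA_X$ is the algebra of observables of a finite set $X$. The group $G$ acts by permuting the spins. A family $h_x\in\cA_{B_x(\ell)}$, $x\in\Gamma$, is called \emph{symmetric} if each $h_x$ commutes with global $SU(2)$ rotations and with time reversal, and $gh_xg^{-1}=h_{gx}$ for all $g\in G$. We write
\[
H_L=\sum_{x\in\Gamma_L}h_x,\qquad H_{x,n}=\sum_{y\in B_x(n)}h_y,
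\]
and let $P_L$ and $P_{x,n}$ be the projections onto their kernels. Positive constants $C,c$ may change from line to line, and never depend on $L$, on a site, or on the radii $k,n$. By $O(n^{-\infty})$ we mean a bound which decays faster than every power, with the same uniformity.

\begin{theorem}[Gapped Spin Liquid]\label{thm:gap}
For every such lattice and every spin $S$ there are $\ell,L_0<\infty$, $\gamma>0$ and a symmetric family of orthogonal projections $h_x\in\cA_{B_x(\ell)}$ such that, for all even $L\ge L_0$:
\begin{enumerate}
\item $\ker H_L$ has dimension $2^d$ and consists of singlets;
\item $H_L\ge\gamma(\1-P_L)$;
\item $P_LAP_L$ is a multiple of $P_L$ for every $A\in\cA_{B_x(L^*)}$.
\end{enumerate}
\end{theorem}

The case of main interest is $d=2$, $S=1/2$. The remaining results concern the same interaction.

\begin{theorem}[Ground State Indistinguishability]\label{thm:ltqo}
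There is a state $\omega$ of the infinite lattice such that, for all $x\in\Gamma$, $1\le k\le n$ and $A\in\cA_{B_x(k)}$,
\begin{equation}\label{eq:ltqo}
\|P_{x,n}AP_{x,n}-\omega(A)P_{x,n}\|\le Cn^de^{-c(n-k)}\|A\|.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:state}
The state $\omega$ is the only state that vanishes on all $h_x$, and the only ground state that is invariant under a subgroup of finite index in $\mathbb L$. It is pure, has exponentially decaying correlations, and is invariant under $G$, $SU(2)$ and time reversal. For all local $A$ with $\omega(A)=0$,
\begin{equation}\label{eq:bulkgap}
\sum_x\omega(A^*[h_x,A])\ge\gamma\,\omega(A^*A).
\end{equation}
\end{corollary}

The perturbations in the next theorem need not have any symmetry.

\begin{theorem}[Spectral Gap Stability]\label{thm:stability}
For every $b>0$ there are $s_0>0$ and $L_1<\infty$ with the following property. Let $L\ge L_1$ be even and $\Phi=\sum_{x\in\Gamma_L}\sum_{n\ge1}\Phi(x,n)$, where $\Phi(x,n)\in\cA_{B_x(n)}$ is self-adjoint and $\|\Phi(x,n)\|\le e^{-bn}$. For $0\le s\le s_0$, the lowest $2^d$ eigenvalues of $H_L+s\Phi$ lie in an interval of length $O(L^{-\infty})$ and are at distance at least $\gamma/2$ from the rest of the spectrum.
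\end{theorem}

The last result identifies the topological order.

\begin{theorem}[The Phase]\label{thm:phase}
One can add a bounded number of ancilla qubits per site so that the following holds, with $\mathcal N$ the number of excited ancillas. For even $L\ge L_0$, a piecewise smooth path of Hamiltonians joins $H_L+\mathcal N$ to the sum of the toric code on the edges of $\Gamma_L$ and on-site terms which fix all other degrees of freedom in a product state. Along the path there are exactly $2^d$ ground states. The inverse gap, the range, and the norms of the local terms and of their derivatives are bounded uniformly in $L$.
\end{theorem}

We remark that for $S=1/2$ on the square or triangular lattice, no nontrivial symmetric interaction has commuting terms. Indeed, let $h$ be $SU(2)$-invariant and not a scalar, and let $u,v$ be the lexicographically largest and smallest sites of its support. The supports of $h$ and of its translate $h'$ by $u-v$ meet only in $u$. Write $h=\sum_{i=0}^3\sigma_u^iA_i$ and $h'=\sum_{i=0}^3\sigma_u^iA'_i$. By rotation invariance $A_1,A_2,A_3$ are linearly independent, and so are $A_1',A_2',A_3'$. Hence $[h,h']=2\mathrm i\sum\epsilon_{ijk}\sigma^k_u\otimes A_i\otimes A'_j\ne0$.

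\section{The spectral gap and its stability}\label{sec:stability}

The proofs compare $H_L$ with a Hamiltonian on an enlarged Hilbert space. Its properties are listed in the next proposition, which is proved in Section~\ref{sec:proof}. In this section we take it for granted.

Suppose that ancilla qubits with a reference vector $\ket0$ have been added to $\Gamma_L$, and that $U$ is a unitary on the enlarged space. For a vector $\psi$ and an operator $A$ of the spin system put
\[
V\psi=U^*(\psi\otimes\ket0),\qquad \hat A=U^*(A\otimes\1)U.
\]
Then $V$ is an isometry and $VA=\hat AV$. Given nonnegative operators $\mathsf h_x$ on the enlarged space, put $\mathsf H=\sum_x\mathsf h_x$ and $\mathsf H_{x,n}=\sum_{y\in B_x(n)}\mathsf h_y$. Let $\mathsf P$ and $\mathsf P_{x,n}$ be the projections onto their kernels.

\begin{proposition}\label{prop:dilation}
There is a symmetric family of projections $h_x\in\cA_{B_x(\ell)}$ with the following property. For all large even $L$ there are $2^d$ orthonormal singlets $\Psi_a\in\ker H_L$, and $U$, $\mathsf h_x$ as above, such that:
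\begin{enumerate}
\item[(D1)] $V^*\mathsf h_xV\le Ch_x$.
\item[(D2)] The vectors $V\Psi_a$ span $\ker\mathsf H$, and $\mathsf H\ge c(\1-\mathsf P)$.
\item[(D3)] Let $\omega_L(A)=2^{-d}\sum_a\ip{\Psi_a,A\Psi_a}$. If $A\in\cA_{B_x(k)}$ with $1\le k\le L^*$, then $\mathsf P\hat A\mathsf P=\omega_L(A)\mathsf P$, and for $n\ge k$
\[
\|\mathsf P_{x,n}\hat A\mathsf P_{x,n}-\omega_L(A)\mathsf P_{x,n}\|\le Cn^de^{-c(n-k)}\|A\|.
\]
\item[(D4)] $\sum_{x}(\1-\mathsf P_{x,n})\le Cn^{d+1}\mathsf H$ for all $n\ge1$.
\end{enumerate}
\end{proposition}

No symmetry is required of $U$ or $\mathsf h_x$.

\begin{proof}[Proof of Theorems~\ref{thm:gap} and \ref{thm:ltqo}]
By (D1) and (D2),
\[
CH_L\ge V^*\mathsf HV\ge c\Big(\1-\sum_a\ket{\Psi_a}\langle\Psi_a|\Big).
\]
This gives parts (1) and (2) of Theorem~\ref{thm:gap}. Part (3) follows from the identity in (D3).

If $H_{x,n}\psi=0$, then $\mathsf H_{x,n}V\psi=0$ by (D1). Thus $VP_{x,n}=\mathsf P_{x,n}VP_{x,n}$. Since $A=V^*\hat AV$, the bound in (D3) gives \eqref{eq:ltqo} with $\omega_L$ in place of $\omega$, as soon as $L$ is large compared with $n$. As $P_{x,n}\neq0$ and $n$ is arbitrary, $\omega_L(A)$ is a Cauchy sequence. Its limit $\omega(A)$ satisfies \eqref{eq:ltqo}.
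\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:state}]
Clearly $\omega(h_x)=0$. If a state $\varphi$ vanishes on all $h_x$, then $\varphi(P_{x,n})=1$, and $\varphi(A)=\varphi(P_{x,n}AP_{x,n})\to\omega(A)$. The set of such states is a face of the state space and is preserved by the symmetries, so $\omega$ is pure and symmetric. A periodic ground state minimizes the mean energy \cite{BKR}, and therefore vanishes on all $h_x$.

If $A'$ is supported outside $B_x(n+\ell)$, then $\omega(AA')=\omega(P_{x,n}AP_{x,n}A')$, and \eqref{eq:ltqo} gives exponential decay of correlations. Finally, Theorem~\ref{thm:gap} gives $\ip{A\Psi_a,H_LA\Psi_a}\ge\gamma(\omega_L(A^*A)-|\omega_L(A)|^2)$ for large $L$, and \eqref{eq:bulkgap} follows in the limit.
\end{proof}

For stability we follow \cite{BH,MZ}, with (D4) in place of the local gap condition of \cite{MZ}. We quote the first step of their argument, which uses only quasi-adiabatic continuation and Lieb--Robinson bounds. It applies to $\Gamma_L$ after each unit cell is grouped into one site.

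\begin{lemma}[{\cite{BH}, \cite[Section V]{MZ}}]\label{lem:flow}
Let $\Phi$ be as in Theorem~\ref{thm:stability}, and let $s_1\le1$. Suppose that for $0\le s\le s_1$ the lowest $2^d$ eigenvalues of $H_L+s\Phi$ are at distance at least $\gamma/2$ from the others. Then for such $s$ the operator $H_L+s\Phi$ is unitarily equivalent to $H_L+\sum_xX_x$, where $X_x$ is self-adjoint, $[X_x,P_L]=0$ and $\|X_x\|\le Cs$. Moreover, there are self-adjoint $X_{x,n}\in\cA_{B_x(n)}$ with $\|X_x-X_{x,n}\|\le s\,O(n^{-\infty})$. The bounds depend only on $b$, $\gamma$ and the unperturbed interaction.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Let $s\le s_1$ be as in Lemma~\ref{lem:flow}. Fix $x$, and put $Y=X_x-\omega_L(X_x)$ and $Y_n=X_{x,n}-\omega_L(X_x)$. Theorem~\ref{thm:gap}(3), applied to $X_{x,\lfloor L^*\rfloor}$, gives
\[
\|YP_L\|=\|P_LYP_L\|\le s\,O(L^{-\infty}).
\]
Hence $\omega_L(Y_n^2)\le s^2O(n^{-\infty})$ for $1\le n\le L^*$. By (D3) for $Y_n^2$, the same bound holds for $\|\hat Y_n\mathsf P_{x,2n}\|^2$. Therefore $\|\hat Y\mathsf P_{x,2n}\|\le s\,O(n^{-\infty})$.

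Set $Z_0=0$ and $Z_n=(\1-\mathsf P_{x,2n})\hat Y(\1-\mathsf P_{x,2n})$, so that $\|\hat Y-Z_n\|\le s\,O(n^{-\infty})$. The self-adjoint operator $Z_n-Z_{n-1}$ has norm at most $s\,O(n^{-\infty})$ and vanishes on the range of $\mathsf P_{x,2n}$. Telescoping gives
\[
\pm\hat Y\le s\sum_{1\le n\le L^*}O(n^{-\infty})(\1-\mathsf P_{x,2n})+s\,O(L^{-\infty}).
\]
Now sum over $x$, use (D4), conjugate by $V$ and use (D1). With $E=\sum_x\omega_L(X_x)$ this yields
\[
\pm\Big(\sum_xX_x-E\Big)\le CsH_L+\delta_L,\qquad\delta_L=O(L^{-\infty}).
\]
Suppose $Cs<1$. By the min-max principle, the lowest $2^d$ eigenvalues of $H_L+s\Phi$ are within $\delta_L$ of $E$, and all others are at least $E+(1-Cs)\gamma-\delta_L$.

Choose $s_0\le1$ and $L_1$ so that $Cs_0\gamma+2\delta_L\le\gamma/4$ for $L\ge L_1$. If the separation is at least $\gamma/2$ on $[0,s_1]$ with $s_1\le s_0$, then it is at least $3\gamma/4$ there. By continuity of the eigenvalues, it is at least $\gamma/2$ on all of $[0,s_0]$.
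\end{proof}

\section{Construction of the ground states}\label{sec:gs}

The construction depends on one large length $r$, which plays the role of the decoration parameter in \cite{LMY}. It is fixed, depending only on the lattice, so large that the geometric conditions of this section and Lemma~\ref{lem:contract} hold. After that $L$ is taken large.

\subsection{The hard core gas}
Put
\begin{equation}\label{eq:parameters}
R=r^{5/4},\qquad R'=6\kappa R,\qquad q=\lceil C_1r^{d/4}\rceil.
\end{equation}
Here $C_1\ge1$ is independent of $r$, and is so large that a ball of radius $R+R'$ contains at most $q/2$ points with mutual distances greater than $r$.

A \emph{marker} is an element $m=(g,j)$ of $\cM=G_L\times\{1,\dots,q\}$. Its \emph{position} is $x_m=g0$ and its \emph{label} is $j_m=j$. The group $G_L$ acts freely on $\cM$ by left multiplication. Two distinct markers \emph{conflict} if their positions are within distance $r$, or if their labels are equal and their positions are within distance $R'$. A marker \emph{covers} the sites within distance $R$ of its position.

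A set $\xi\subset\cM$ is \emph{hard core} if it contains no conflicting pair. It is \emph{admissible} if in addition it covers every site. Admissible sets exist by Lemma~\ref{lem:count}. Let $\Delta$ be the number of markers which equal, or conflict with, a given one. The gas is the probability measure
\begin{equation}\label{eq:mu}
\mu(\xi)\propto z_0^{|\xi|}\,\1[\xi\text{ is admissible}],\qquad z_0=\frac1{2\Delta}.
\end{equation}
It is invariant under $G_L$.

\subsection{Tiles and links}
Let $\xi$ be admissible. Assign each site $v$ to the marker $m\in\xi$ which minimizes $(\dist(v,x_m),j_m)$ in lexicographic order. The minimal graph distance is at most $\kappa R$. Markers that attain it are thus within $2\kappa R$ of each other and have different labels, so the assignment is well defined. The \emph{tile} $T_m$ is the set of sites assigned to $m$. It satisfies
\begin{equation}\label{eq:tile}
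B_{x_m}\big(r/(2\kappa)\big)\subset T_m\subset B_{x_m}(\kappa R).
\end{equation}
Tiles are connected. Indeed, a step from $v\in T_m$ along a shortest path to $x_m$ lowers the graph distance to $x_m$ by one and that to any other marker by at most one, so it stays in $T_m$.

Two markers are \emph{neighbors} if an edge joins their tiles. By the choice of $R'$, a marker and its neighbors have pairwise different labels. The tile of $m$, and the markers to which the adjacent sites are assigned, depend only on the part of $\xi$ in $B_{x_m}(R')$.

Call a set $\eta$ of edges of $\Gamma_L$ \emph{odd} if every site lies on an odd number of its edges. Odd sets exist because $\Gamma_L$ is connected and has an even number of sites. Two odd sets differ by a cycle mod $2$. Modulo boundaries of two-dimensional faces, they therefore fall into $2^d$ classes, which we index by $a$.

Given $\xi$ and an odd set $\eta$, say that two neighbors are \emph{linked} if an odd number of edges of $\eta$ join their tiles. Let $J_m\subset\{1,\dots,q\}$ be the set of labels of the markers linked to $m$. Counting the ends of edges of $\eta$ in $T_m$ shows that
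\begin{equation}\label{eq:parity}
|J_m|\equiv|T_m|\pmod2.
\end{equation}
The \emph{pattern} of $(\xi,\eta)$ is $\pi=\{(m,J_m):m\in\xi\}$. It determines $\xi$ and the links. Let $\cP_a(\xi)$ be the set of patterns obtained from odd sets of class $a$.

\begin{lemma}\label{lem:fiber}
Fix an admissible $\xi$. All odd sets with a given pattern belong to the same class, and their number does not depend on the pattern. They are obtained by first choosing, for each pair of neighbors, any set of edges between their tiles with the prescribed parity, and then choosing edges inside each tile so that all degrees are odd. The number of possibilities in the second step does not depend on the first choice.
\end{lemma}

\begin{proof}
Two odd sets with the same pattern differ by a cycle which has an even number of edges between any two tiles. Pair these edges, and close each pair to a cycle by paths in the two tiles. After these cycles are subtracted, each remaining component lies in one tile. All of these cycles have bounded diameter, so they are boundaries when $L$ is large.

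After the first step, the number of sites of $T_m$ which need an odd number of inner edges is even, by \eqref{eq:parity}. Since $T_m$ is connected, the possible sets of inner edges form a coset of its cycle space. The counting statements follow.
\end{proof}

\subsection{An orthonormal family of singlets}
We now attach a singlet $\ket\pi$ to each pattern. A \emph{valence bond} is the normalized singlet of an ordered pair of spins. All vectors in this subsection are chosen real in the standard product basis.

By Lemma~\ref{lem:F} there is a finite set $F\subset\Gamma$ of even size, independent of $r$, such that
\begin{equation}\label{eq:F}
|gF\cap F|<|F|/2\qquad\text{for all }g\in G\setminus\{e\}.
\end{equation}
Put $\rho=r/(10\kappa)$ and fix a partition
\[
B_0(\rho)=F\cup D\cup W\cup M_1\cup M_2
\]
with $|D|=8q$, $|W|\in\{q,q+1\}$, $|M_1|=|M_2|$ and
\begin{equation}\label{eq:M}
M_1\supset B_0(\rho/4)\setminus F,\qquad M_2\supset B_0(\rho)\setminus B_0(\rho-15).
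\end{equation}
This is possible for large $r$. The inner ball contains a fraction $4^{-d}+o(1)$ of the sites of $B_0(\rho)$, while the outer shell, $D$ and $W$ need a fraction $o(1)$. The choice of $|W|$ fixes the parity. We also assume $F\subset B_0(\rho/4-11)$ and $\rho+3\le r/(2\kappa)$.

Fix distinct sites $p_1,\dots,p_q\in W$. Four spins have at least two orthogonal singlets, so the spins of $D$ have at least $4^q\ge q2^q$. Fix orthonormal singlets $\phi_{j,J}$ on $D$, indexed by $1\le j\le q$ and $J\subset\{1,\dots,q\}$.

Consider first a marker $(e,j)$ with tile $T$ and label set $J$. On $T\setminus\{p_i:i\in J\}$ we define a vector $\chi_{j,T,J}$ as the tensor product of:
\begin{itemize}
\item a fixed covering of $F$ by valence bonds;
\item the vector $\phi_{j,J}$ on $D$;
\item the singlet on $M_1\cup M_2$ in which $M_1$ and $M_2$ each have maximal total spin;
\item a covering of the remaining sites by valence bonds, chosen once for each $(T,J)$, in which every site outside $B_0(\rho+3)$ belongs to a bond of length at most $6$.
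\end{itemize}
The last covering exists. The number of remaining sites is even by \eqref{eq:parity}, Lemma~\ref{lem:pairs} provides the short bonds, and the sites left over can be paired arbitrarily.

For a general pattern define
\begin{equation}\label{eq:pi}
\ket\pi=\bigotimes_{m=(g,j)\in\xi}g\,\chi_{j,\,g^{-1}T_m,\,J_m}\ \otimes\bigotimes_{\substack{(g,j),(g',j')\text{ linked}\\ j<j'}}\big(\text{valence bond on }(gp_{j'},g'p_j)\big).
\end{equation}
Every site occurs in exactly one factor. Thus $\ket\pi$ is a real normalized singlet, and hence invariant under time reversal. By construction $g\ket\pi=\ket{g\pi}$ for $g\in G_L$.

Let $P^{\max}_M$ be the projection onto maximal total spin in $M$. For $m=(g,j)$ put
\[
\Pi_{m,J}=g\,\big(P^{\max}_{M_1}\otimes P^{\max}_{M_2}\otimes\ket{\phi_{j,J}}\langle\phi_{j,J}|\big)\,g^{-1}.
\]
These projections need not commute. On the vectors $\ket\pi$, however, they act as classical variables.

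\begin{lemma}[Reading a pattern]\label{lem:read}
For every pattern $\pi$, every $m\in\cM$ and every $J$,
\[
\Pi_{m,J}\ket\pi=\1[(m,J)\in\pi]\,\ket\pi.
\]
In particular, the vectors $\ket\pi$ are orthonormal.
\end{lemma}

\begin{proof}
By covariance we may take $m=(e,j)$. If $(m,J)\in\pi$, the claim is clear. Suppose conversely that $\Pi_{m,J}\ket\pi\ne0$. The projection $P_M^{\max}$ annihilates a valence bond with both ends in $M$. So no valence bond of \eqref{eq:pi} lies inside $M_1$ or inside $M_2$.

Let $v$ be a site with $\rho-8\le|v|\le\rho-6$. Then $B_v(6)\subset M_2$ by \eqref{eq:M}, so $v$ belongs to no bond of length at most $6$. Hence $v$ is within $\rho+3$ of a marker of $\pi$. All markers found in this way lie in $B_0(2\rho)$. Since $4\rho<r$, they are one and the same marker $m'=(g,j')$.

If $x_{m'}\ne0$, choose $v$ within distance one of $-(\rho-7)x_{m'}/|x_{m'}|$. Then
\[
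\rho+3\ge|v-x_{m'}|\ge|x_{m'}|+\rho-8.
\]
Thus $|x_{m'}|\le11$, and $gF\subset B_0(\rho/4)\subset F\cup M_1$. If $g\ne e$, then by \eqref{eq:F} more than half of $gF$ lies in $M_1$. One of the valence bonds which cover $gF$ then lies inside $M_1$, a contradiction. So $g=e$, and $D$ carries the vector $\phi_{j',J_{m'}}$. Orthogonality gives $j'=j$ and $J_{m'}=J$.
\end{proof}

The ground states will be
\begin{equation}\label{eq:Psi}
\Psi_a=\sum_{\xi\text{ admissible}}\sqrt{\frac{\mu(\xi)}{|\cP_a(\xi)|}}\ \sum_{\pi\in\cP_a(\xi)}\ket\pi .
\end{equation}
By Lemmas~\ref{lem:fiber} and \ref{lem:read} they are $2^d$ orthonormal real singlets, and $G_L$ permutes them. Their span $\cG_L$ is therefore invariant under all the symmetries. For $S=1/2$, each $\Psi_a$ is a superposition of valence bond coverings with bonds of bounded length.

\subsection{The enlarged Hilbert space}\label{sec:circuit}
We add three kinds of ancillas. For each $m\in\cM$ there are one \emph{marker qubit} and $q$ \emph{link qubits}, placed at $x_m$. For each edge there is an \emph{edge qubit}, placed at one of its ends by a translation invariant rule. The vector $\ket0$ has all ancillas unexcited.

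Let $\Xi=\sum_\xi\sqrt{\mu(\xi)}\ket\xi$ on the marker qubits. On the edge qubits, let $\Sigma_a$ be the normalized uniform superposition of the odd sets of class $a$. With $\ket\uparrow$ the fully polarized state of the spins, put
\[
\Omega_a=\ket\uparrow\otimes\Xi\otimes\Sigma_a\otimes\ket0_{\rm link}.
\]

We transform $\Omega_a$ in five stages. Each stage has one gate for each $m\in\cM$, supported in $B_{x_m}(R')$. In stages 1--4 the gate is controlled by the marker qubits, and acts only if $m\in\xi$.
\begin{enumerate}
\item Compute $J_m$ from the edge qubits and add it to the link qubits of $m$.
\item Controlled by the edges leaving $T_m$, map the uniform superposition of the compatible sets of inner edges to $\ket0$.
\item Controlled by $J_m$, and for each neighbor $m'$ with a larger label, map the uniform superposition of the sets of edges between $T_m$ and $T_{m'}$ with the prescribed parity to $\ket0$.
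\item Controlled by $J_m$, turn polarized spins into the factor of \eqref{eq:pi} that belongs to $m$, and into the valence bonds from $m$ to linked markers with larger labels.
\item Apply $\sum_J\Pi_{m,J}\otimes\sigma_{m,J}+(\1-\sum_J\Pi_{m,J})\otimes\1$, where $\sigma_{m,J}$ flips the marker qubit of $m$ and its link qubits with index in $J$.
\end{enumerate}
In stages 1--4 we fix one unitary for each value of the local control data that occurs for some admissible set and odd set on some large torus. For all other values we use the identity. These choices are made translation invariant and independent of $L$. The gate in stage 5 is unitary because the $\Pi_{m,J}$ with fixed $m$ are mutually orthogonal.

Let $N_0$ be the number of markers within distance $2R'$ of a given one, itself included. A \emph{schedule} is a coloring of $\cM$ by $\{1,\dots,N_0\}$ in which distinct markers within distance $2R'$ have different colors. Any such coloring of a subset of $\cM$ extends greedily to a schedule. Applying the gates of each stage color by color defines a circuit $U$ of depth $5N_0$.

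\begin{lemma}\label{lem:circuit}
For every schedule, $U\Omega_a=\Psi_a\otimes\ket0$.
\end{lemma}

\begin{proof}
Fix an admissible $\xi$. Within each of the first four stages, the gates have disjoint targets and do not change each other's controls, so their order is irrelevant. By Lemma~\ref{lem:fiber}, stage 1 produces the uniform superposition over $\pi\in\cP_a(\xi)$ of the link data of $\pi$, tensored with the uniform superposition of the odd sets with pattern $\pi$. By the same lemma, stages 2 and 3 reset the edge qubits. Stage 4 puts the spins in the state $\ket\pi$. By Lemma~\ref{lem:read}, the gates of stage 5, in any order, leave $\ket\pi$ unchanged and reset the marker and link qubits. Summing over $\xi$ gives \eqref{eq:Psi}.
\end{proof}

\section{Indistinguishability of ground states}\label{sec:ind}

It remains to find a Hamiltonian for $\Xi$ and to control its local ground states, uniformly in the boundary condition.

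\subsection{Birth and death dynamics}
For Theorem~\ref{thm:phase} we also need to soften the covering constraint. We therefore consider the parameters
\begin{equation}\label{eq:path}
(\theta,z)\in\big([0,1]\times\{z_0\}\big)\cup\big(\{1\}\times[0,z_0]\big).
\end{equation}
The gas \eqref{eq:mu} corresponds to $(0,z_0)$. Let $u(m,\xi)$ be the number of sites covered by $m$ and by no element of $\xi\setminus\{m\}$. We use the convention $0^0=1$.

Define a Markov process $\xi_t$ on all hard core sets, with generator $\cL$, as follows. Each marker $m$ has a birth clock of rate $z$ and a death clock of rate $1$, all independent and Poisson. When its birth clock rings, $m$ is added unless this creates a conflict. When its death clock rings, $m$ is removed with probability $\theta^{2u(m,\xi)}$, as decided by an independent uniform variable attached to the ring. The process is reversible with respect to the weights
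\begin{equation}\label{eq:weights}
z^{|\xi|}\,\theta^{\,2\,\#\{\text{uncovered sites}\}}.
\end{equation}
Processes with different initial conditions always use the same clocks and uniform variables.

An update of $m$ depends only on markers within distance $R'$. A disagreement can therefore spread only along a \emph{chain}, that is, a sequence of rings at increasing times in which consecutive markers are within distance $R'$. Let $\nu$ be twice the largest number of markers within distance $R'$ of a site. The probability that $[0,t]$ contains a chain of $n$ rings starting within distance $R'$ of a given site is at most
\begin{equation}\label{eq:speed}
(\nu t)^n/n!\le e^{-n}\qquad\text{if }n\ge e^2\nu t.
\end{equation}

\begin{lemma}\label{lem:contract}
If $r$ is large enough, then for all parameters \eqref{eq:path}, all hard core $\xi,\xi'$ and all $t\ge0$,
\[
\bE\,|\xi_t\triangle\xi'_t|\le Ce^{-ct}\,|\xi\triangle\xi'|.
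\]
\end{lemma}

\begin{proof}
Until $r$ is fixed at the end of the proof, constants do not depend on $r$. Let $\lambda=c_0r^{d/4}$ be as in Lemma~\ref{lem:count}.

We first show that for $z=z_0$ the covering constraint soon becomes inactive. Let $N$ be the number of markers of $\xi$ that cover a given site, and let $f=2^{-N}$. The number $N$ decreases at rate at most $N$. By Lemma~\ref{lem:count}, it increases at rate at least $\lambda-N/2$. Hence, for $\lambda\ge10$,
\[
\cL f\le\Big(\frac{5N}4-\frac\lambda2\Big)f\le-\frac\lambda4f+\frac\lambda4\,2^{-\lambda/5}.
\]
The last step is immediate for $N\le\lambda/5$, and for larger $N$ it holds because $N2^{-N}$ is decreasing. Thus $\bE f(\xi_t)\le e^{-\lambda t/4}+2^{-\lambda/5}$ for every initial condition. If $u(m,\xi)>0$, then some site covered by $m$ has $N\le1$. So for $t\ge1$
\begin{equation}\label{eq:pivotal}
\Pr\big[u(m,\xi_t)>0\text{ or }u(m,\xi_t')>0\big]\le p:=CR^d2^{-\lambda/5}.
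\end{equation}

Next let $\delta_t(m)=\Pr[m\in\xi_t\triangle\xi'_t]$. A death ring at $m$ removes $m$ from both sets, unless $\theta<1$ and the event in \eqref{eq:pivotal} occurs. A birth ring creates a disagreement at $m$ only if the sets disagree at a marker which conflicts with $m$. Hence, for all parameters \eqref{eq:path} and $t\ge1$,
\[
\frac{d}{dt}\delta_t(m)\le-\delta_t(m)+z\Delta\max_{m'}\delta_t(m')+p.
\]
Since $z\Delta\le1/2$, at time $t=\lambda$ this gives
\begin{equation}\label{eq:delta}
\max_m\delta_\lambda(m)\le e^{-(\lambda-1)/2}+2p.
\end{equation}

Now suppose that $\xi$ and $\xi'$ differ in one marker, and put $n_0=\lceil e^2\nu\lambda\rceil$. Use \eqref{eq:delta} within distance $n_0R'$ of that marker and \eqref{eq:speed} farther away. Then
\[
\bE|\xi_\lambda\triangle\xi'_\lambda|\le Cq(n_0R')^d\big(e^{-(\lambda-1)/2}+2p\big)+Cq\sum_{n\ge n_0}\big((n+1)R'\big)^de^{-n}.
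\]
The numbers $q,R',n_0$ grow at most like powers of $r$, and $n_0\ge\lambda=c_0r^{d/4}$. So the right side tends to zero as $r\to\infty$. Fix $r$ so that it is at most $1/2$. The same sum with $\delta_t\le1$ bounds $\bE|\xi_t\triangle\xi_t'|$ by a constant for $t\le\lambda$.

Any two hard core sets are joined, through their intersection, by $|\xi\triangle\xi'|$ single changes within the hard core sets. The triangle inequality therefore gives $\bE|\xi_\lambda\triangle\xi_\lambda'|\le\frac12|\xi\triangle\xi'|$ in general. The lemma follows from the Markov property.
\end{proof}

For an arbitrary set $\xi\subset\cM$, let $w_y(\xi)$ be the indicator that a marker of $\xi$ in $B_y(R')$ conflicts with another marker of $\xi$. Let $w'_y(\xi)$ be the indicator that a site of $B_y(R)$ is uncovered. Fix a site $x$, and call $\xi$ \emph{$n$-good} if $w_y=w_y'=0$ for all $y\in B_x(n)$.

The \emph{restricted process} has parameters $(0,z_0)$ and uses only the clocks in $B_x(n)$. It preserves the $n$-good sets, and on them it is reversible with respect to the weights $z_0^{|\xi|}$. We denote its generator by $\cL_n$. The ball may wrap around the torus.

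\begin{lemma}\label{lem:local}
Let $1\le k\le n$ and $t=(n-k)/(2e^2\nu R')$. Run the restricted process from two $n$-good sets. Except on an event of probability at most $\varepsilon(k,n)=Cn^de^{-c(n-k)}$:
\begin{enumerate}
\item[(a)] the two processes agree in $B_x(k)$ at time $t$;
\item[(b)] if they initially agree outside $B_x(k)$, they agree everywhere at time $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\xi$ consist of the markers of $\xi$ within distance $R'$ of $B_x(n)$. It is hard core, has at most $Cn^d$ elements, and contains every marker that the restricted process sees. By Lemma~\ref{lem:contract}, the unrestricted processes started from $\bar\xi$ and $\bar\xi'$ coincide at time $t$, except with probability $Cn^de^{-ct}$.

By \eqref{eq:speed} we may also exclude all chains in $[0,t]$ which start within distance $R'$ of $B_x(n)$ and have at least $(n-k)/(2R')$ rings. Then each restricted process agrees with its unrestricted version in $B_x((n+k)/2)$. So the two restricted processes agree in this ball at time $t$, which gives (a). In case (b) they also agree outside this ball, because no disagreement can travel there from $B_x(k)$.
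\end{proof}

\subsection{The Hamiltonian of the gas}
We view vectors of the marker qubits as functions of $\xi\subset\cM$. If $m\notin\xi$ and $m$ conflicts with no element of $\xi$, set
\[
(b_m\psi)(\xi)=\theta^{u(m,\xi)}\psi(\xi\cup\{m\})-\sqrt z\,\psi(\xi).
\]
Otherwise set $(b_m\psi)(\xi)=0$. Define
\[
\mathsf h_y^{\rm g}(\theta,z)=w_y+\sum_{m:\,x_m=y}b_m^*b_m,\qquad \mathsf h_y^{\rm g}=\mathsf h^{\rm g}_y(0,z_0)+w_y'.
\]
These operators are supported in $B_y(2R')$. Each $b_m^*b_m$ commutes with all $w_y$, and for $\theta=0$ also with all $w_y'$. Write $K(\theta,z)=\sum_y\mathsf h^{\rm g}_y(\theta,z)$, $K=\sum_y\mathsf h_y^{\rm g}$ and $K_{x,n}=\sum_{y\in B_x(n)}\mathsf h^{\rm g}_y$. Let $Q_{x,n}$ be the projection onto $\ker K_{x,n}$.

\begin{proposition}\label{prop:gas}\leavevmode
\begin{enumerate}
\item The operators $K$ and $K(\theta,z)$ have one-dimensional kernels and gaps at least $c$. The kernels of $K$ and $K(0,z_0)$ are spanned by $\Xi$.
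\item If $A$ acts on the marker qubits in $B_x(k)$ and $1\le k\le n$, then
\[
\|Q_{x,n}AQ_{x,n}-\ip{\Xi,A\Xi}Q_{x,n}\|\le Cn^de^{-c(n-k)}\|A\|.
\]
\item $\sum_x(\1-Q_{x,n})\le Cn^{d+1}K$ for all $n\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On the span of the sets with a conflict, $K(\theta,z)\ge1$. Let $\theta,z>0$. On the span of the hard core sets, division by the square root of \eqref{eq:weights} turns $K(\theta,z)$ into $-\cL$. If $\cL f=-\epsilon f$, Lemma~\ref{lem:contract} gives $e^{-\epsilon t}|f(\xi)-f(\xi')|=O(e^{-ct})$ as $t\to\infty$. So $f$ is constant or $\epsilon\ge c$.

The cases $\theta=0$ and $z=0$ follow by continuity of the eigenvalues. As $\theta\to0$ the ground state tends to $\Xi$. Finally, $K\ge K(0,z_0)$ and $K\Xi=0$.

For the other two parts, note that $K_{x,n}\ge1$ on the span of the sets which are not $n$-good. On the span of the $n$-good sets, the substitution $\psi(\xi)=z_0^{|\xi|/2}f(\xi)$ turns $K_{x,n}$ into $-\cL_n$.

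(2) After enlarging $C$ we may assume that $n\ge k+R'$ and $\varepsilon(k,n)<1$. Let $\psi=z_0^{|\xi|/2}f$ be a unit vector in $\ker K_{x,n}$. Then $f$ is supported on the $n$-good sets and is constant along the restricted process. In particular $|\psi|^2$ is a stationary law. By Lemma~\ref{lem:local}(b), $f$ takes equal values on $n$-good sets which agree outside $B_x(k)$. Thus
\[
\psi=\sum_\zeta\alpha_\zeta\,\Xi_\zeta\otimes\ket\zeta .
\]
Here $\zeta$ runs over the sets of markers outside $B_x(k)$ which can be completed to an $n$-good set by a set $\sigma$ of markers in $B_x(k)$. The unit vector $\Xi_\zeta$ is proportional to the sum of $z_0^{|\sigma|/2}\ket\sigma$ over these completions.

The conditions on $\sigma$ are that its markers take part in no conflict, and that $\sigma\cup\zeta$ covers all sites within distance $R$ of $B_x(k)$. They involve only the part of $\zeta$ in $B_x(k+R')$. Therefore
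\begin{equation}\label{eq:bb}
\ip{\psi,A\psi}=\sum_\xi|\psi(\xi)|^2f_A(\xi),\qquad f_A(\xi)=\ip{\Xi_\zeta,A\Xi_\zeta},
\end{equation}
where $|f_A|\le\|A\|$, and $f_A$ depends neither on $\psi$ nor on the markers outside $B_x(k+R')$. This function is the analogue of the bulk-boundary map of \cite{LMY}.

Formula \eqref{eq:bb} also holds for $\psi=\Xi$. Start two restricted processes from the stationary laws $|\psi|^2$ and $\mu$. Lemma~\ref{lem:local}(a) gives
\[
|\ip{\psi,A\psi}-\ip{\Xi,A\Xi}|\le2\varepsilon(k+R',n)\|A\|.
\]
This proves (2), since the norm of an operator is at most twice its numerical radius.

(3) Let $t=n/(2e^2\nu R')$. Consider functions on the $2n$-good sets, with the weights $z_0^{|\xi|}$. Let $\mathcal E$ be the conditional expectation given the markers outside $B_x(n)$. Its range corresponds to a subspace of $\ker K_{x,n}$.

By Lemma~\ref{lem:local}(b), the operator $(\1-\mathcal E)e^{t\cL_{2n}}$ has norm at most $2\varepsilon(n,2n)$ on $L^\infty$. On $L^1$ its norm is at most $2$. By the Riesz--Thorin theorem, its norm on $L^2$ is at most $2\varepsilon(n,2n)^{1/2}$. On the sets which are not $2n$-good, $e^{-tK_{x,2n}}\le e^{-t}$. Altogether
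\[
\epsilon_n:=\max_x\|(\1-Q_{x,n})e^{-tK_{x,2n}}\|\le Ce^{-cn}.
\]
Since $Q_{x,2n}\le Q_{x,n}$,
\[
\1-Q_{x,n}=(\1-Q_{x,n})(\1-e^{-tK_{x,2n}})+(\1-Q_{x,n})e^{-tK_{x,2n}}(\1-Q_{x,2n}).
\]
Using $(1-e^{-s})^2\le s$ for $s\ge0$, we obtain
\begin{equation}\label{eq:doubling}
\1-Q_{x,n}\le2tK_{x,2n}+2\epsilon_n^2(\1-Q_{x,2n}).
\end{equation}

Let $\beta_n$ be the least constant with $\sum_x(\1-Q_{x,n})\le\beta_nn^{d+1}K$. By (1), $\sup_n\beta_n\le|\Gamma_L|/c$ is finite. Summing \eqref{eq:doubling} over $x$ gives $\beta_n\le C+2^{d+2}\epsilon_n^2\beta_{2n}$. Choose $n_1$, independent of $L$, so that $2^{d+2}\epsilon_n^2\le1/2$ for $n\ge n_1$. Then $\sup_{n\ge n_1}\beta_n\le2C$. For smaller $n$ use $Q_{x,n}\ge Q_{x,n_1}$.
\end{proof}

\subsection{The spin Hamiltonian}\label{sec:proof}
On the edge qubits, with Pauli matrices $X_e$ and $Z_e$, define
\begin{equation}\label{eq:toric}
\mathsf h^{\rm t}_x=\frac12\Big(\1+\prod_{e\ni x}Z_e\Big)+\sum_{f\ni x}\frac12\Big(\1-\prod_{e\in\partial f}X_e\Big),
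\end{equation}
where $f$ runs over the two-dimensional faces that contain $x$. All the projections in \eqref{eq:toric} commute, and their common kernel is spanned by the $\Sigma_a$. Flipping the edges of one odd set turns this model into the usual toric code.

Let $\1-\mathsf h_x^0$ be the projection onto the state in which the spin at $x$ is polarized as in $\ket\uparrow$ and the link qubits at $x$ are unexcited. Set
\[
\mathsf h_x=\mathsf h_x^{\rm g}+\mathsf h_x^{\rm t}+\mathsf h_x^0,\qquad \ell=(10N_0+3)R'.
\]
The three summands act on different tensor factors. Fix $L_0$ so large that $L^*\ge10\ell$ for $L\ge L_0$. We can now define the interaction:
\begin{equation}\label{eq:h}
h_x=\text{the largest projection in $\cA_{B_x(\ell)}$ which annihilates $\cG_L$ for all even $L\ge L_0$.}
\end{equation}
It exists because the projections with this property are closed under taking suprema.

\begin{proof}[Proof of Proposition~\ref{prop:dilation}]
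The spaces $\cG_L$ are invariant under $G$, $SU(2)$ and time reversal, so the family \eqref{eq:h} is symmetric. By definition $H_L\Psi_a=0$. Fix $L\ge L_0$ and a schedule, and let $U$ be the circuit of Section~\ref{sec:circuit}. By Lemma~\ref{lem:circuit}, $V\Psi_a=\Omega_a$. Together with Proposition~\ref{prop:gas}(1), this gives (D2).

Each of the $5N_0$ layers of $U$ enlarges supports by at most $2R'$. Hence
\[
O_x:=V^*\mathsf h_xV=\langle0|U\mathsf h_xU^*\ket0
\]
is a nonnegative element of $\cA_{B_x(\ell)}$, which depends on the schedule only through the colors of the markers in $B_x(\ell)$. It annihilates $\cG_L$. Now let $L'\ge L_0$ be any even integer. Copy these colors to $\Gamma_{L'}$ and extend them to a schedule there. The gates and $\mathsf h_x$ do not depend on the size of the torus, so this produces the same operator $O_x$. Thus $O_x$ also annihilates $\cG_{L'}$. The projection onto its range is therefore at most $h_x$, and $O_x\le\|\mathsf h_x\|h_x$. This is (D1).

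For (D3), note that $\hat A$ is supported in $B_x(k+\ell)$. We may assume $n\ge k+\ell+3$, since otherwise the bound holds after enlarging $C$. Write $\mathsf P_{x,n}=Q_{x,n}\otimes Q'$, where $Q'$ is the projection onto the common kernel of the $\mathsf h_y^{\rm t}$ and $\mathsf h_y^0$ with $y\in B_x(n)$. By Lemma~\ref{lem:toric}, $Q'\hat AQ'=A'\otimes Q'$. Here $A'$ is the partial expectation of $\hat A$ in $\ket\uparrow\otimes\Sigma_a\otimes\ket0_{\rm link}$, which does not depend on $a$. It acts on the marker qubits in $B_x(k+\ell)$, and $\|A'\|\le\|A\|$. It follows that
\[
\ip{\Psi_a,A\Psi_{a'}}=\ip{\Omega_a,\hat A\Omega_{a'}}=\delta_{aa'}\ip{\Xi,A'\Xi}.
\]
This is the identity in (D3), and the bound follows from Proposition~\ref{prop:gas}(2) for $A'$.

Finally, $\1-\mathsf P_{x,n}\le(\1-Q_{x,n})+\sum_{y\in B_x(n)}(\mathsf h_y^{\rm t}+\mathsf h_y^0)$, because the last sum consists of commuting projections. Summing over $x$ and using Proposition~\ref{prop:gas}(3) gives (D4).
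\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
If two nonnegative operators have the same kernel and gaps at least $c$, then so do their convex combinations. This joins $H_L+\mathcal N$ to $U\mathsf HU^*$. Deforming each gate of $U$ to the identity joins $U\mathsf HU^*$ to $\mathsf H$ without changing the spectrum.

Next interpolate linearly from $K$ to $K(0,z_0)$. Then follow \eqref{eq:path} to $(1,0)$, using $\theta$ and $\sqrt z$ as parameters. The gap stays open by Proposition~\ref{prop:gas}(1). The ground state of $K(1,0)$ is the empty set of markers, so a further linear interpolation replaces $K(1,0)$ by the number of markers. Single-qubit rotations on the edges of an odd set complete the path.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Counting lemmas}

\begin{lemma}\label{lem:count}
There is $c_0>0$, independent of $r$, such that the following holds for large $r$ with $\lambda=c_0r^{d/4}$. If $\xi$ is hard core and $N$ of its markers cover a site $v$, then
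\[
z_0\,\big|\{m\notin\xi:\ m\text{ covers }v,\ \xi\cup\{m\}\text{ is hard core}\}\big|\ge\lambda-N/2.
\]
In particular, every maximal hard core set is admissible.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $r$. By \eqref{eq:parameters}, $\Delta\le C(qr^d+R^d)\le Cqr^d$. By the choice of $C_1$, at least $q/2$ labels are not used by $\xi$ in $B_v(R+R')$. There are at least $cqR^d$ markers in $B_v(R-r)$ with such a label, and none of them belongs to $\xi$.

One of these markers can conflict with $m'\in\xi$ only if it is within distance $r$ of $m'$, and then $m'$ covers $v$. So at most $N\Delta$ of them are excluded. The claim follows from $z_0(cqR^d-N\Delta)\ge c_0(R/r)^d-N/2$.
\end{proof}

\begin{lemma}\label{lem:F}
There is a finite set $F\subset\Gamma$ of even size which satisfies \eqref{eq:F}.
\end{lemma}

\begin{proof}
Let $N=|B_0(n)|$, and put each site of $B_0(n)$ into $F$ independently with probability $1/10$. Only $O(N)$ elements $g\in G$ satisfy $gB_0(n)\cap B_0(n)\ne\emptyset$. The fixed points of an isometry $g\ne e$ lie in a hyperplane, so $g$ fixes $O(n^{d-1})$ sites of the ball. Hence $\bE|gF\cap F|\le N/100+O(n^{d-1})$.

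Changing one site changes $|gF\cap F|$ by at most $2$. By the bounded differences inequality \cite{McD} and a union bound, with probability $1-O(Ne^{-cN})$ we have $|F|\ge N/11$ and $|gF\cap F|\le N/50$ for all $g\ne e$. Take $n$ large, and remove one site if $|F|$ is odd.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $T\subset\Gamma$ be finite and connected, with $B_0(\rho+3)\subset T$. There are disjoint pairs of sites in $T\setminus B_0(\rho)$, each at distance at most $6$, whose union contains $T\setminus B_0(\rho+3)$.
\end{lemma}

\begin{proof}
Join two sites of $T'=T\setminus B_0(\rho)$ if their distance is at most $3$. We claim that this graph is connected. Following a path in $T$ towards $0$ joins any site of $T'$, within $T'$, to a site $v$ with $\rho<|v|\le\rho+1$. Such a site is within distance $2$ of the sphere of radius $\rho+2$. Choose a site within distance one of each point of this sphere. These sites lie in $T'$, and points at distance at most one give sites at distance at most $3$. The sphere is connected because $d\ge2$, and the claim follows.

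Take a spanning tree of this graph, rooted at a site of $B_0(\rho+3)$. As long as the tree has at least two vertices, take a deepest one. Pair it with a sibling if it has one, and otherwise with its parent, and delete the pair. What remains is empty or is a tree containing the root. Each pair is at distance at most $6$, and at most the root is left over.
\end{proof}

\subsection{Local ground states of the toric code}
The following fact is standard \cite{Kit,BHM}. We include the proof for our class of lattices.

\begin{lemma}\label{lem:toric}
Let $A$ act on the edge qubits placed in $B_x(k)$, where $k+3\le2L^*$. Let $n\ge k+3$, and let $Q$ be the projection onto the common kernel of the $\mathsf h_y^{\rm t}$ with $y\in B_x(n)$. Then $QAQ=\ip{\Sigma_a,A\Sigma_a}Q$ for every $a$.
\end{lemma}

\begin{proof}
Since $Q\Sigma_a=\Sigma_a$, it suffices to show that $QAQ$ is a multiple of $Q$ for $A=\prod_{e\in\alpha}X_e\prod_{e\in\beta}Z_e$. If $A$ anticommutes with one of the vertex or face operators in \eqref{eq:toric}, then $QAQ=0$. Otherwise $\alpha$ is a cycle and $\beta$ is a cocycle mod $2$. Both lie in the Euclidean ball of radius $k+1$ about $x$, which we lift to $\bR^d$.

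This ball is contractible, so $\alpha$ bounds a set of faces of the polytopes that meet it. Next, $\beta$ is the coboundary of a function $\Gamma\to\bZ_2$. As $d\ge2$, any two sites outside $B_x(k+3)$ are joined by a path avoiding $\beta$. The function is thus constant there, and we may take it to vanish there. Hence $A$ is a product of vertex and face operators, each of which acts as a scalar on the range of $Q$.
\end{proof}

\end{document}
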